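\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\Ow}{O_{\rm w}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{\Large\bfseries Dyson's conjecture on distant spacings for circular $\beta$ ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Dyson conjectured that two spacings $k$ levels apart in the bulk of a random matrix spectrum have covariance asymptotic to $-1/(\beta\pi^2k^2)$. For $\beta=2$ this is known from Painlev\'e theory. We prove it for every $\beta>0$. For the circular $\beta$ ensemble of size $N$ the covariance is shown to be $-1/(\beta N^2\sin^2(\pi k/N))$ to leading order, with an error bound uniform in $k$ and $N$. In the bulk limit it has a complete asymptotic expansion in $1/k^2$, with coefficients polynomial in $\log k$, and the first correction is evaluated. For smooth functions of two distant groups of spacings, the leading covariance is Dyson's term times the derivatives of the two means under dilation. The $1/6$ formula of French, Mello and Pandey, and the $1/f$ law for the power spectrum, are also proved for all $\beta>0$. The method is to continue $k$ to real values and integrate by parts.
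\end{abstract}

\section{Introduction}

\subsection{Spacing covariances for the CUE}
The eigenangles of a Haar distributed $N\times N$ unitary matrix, known as the circular unitary ensemble (CUE), have probability density proportional to the case $\beta=2$ of
\begin{equation}\label{pdf}
\prod_{j<l}|e^{i\theta_l}-e^{i\theta_j}|^\beta .
\end{equation}
For general $\beta>0$ this defines the circular $\beta$ ensemble \cite{Fo10}. Choose an eigenvalue uniformly at random, label it $0$, and label the others in increasing order of angle. Put $x_j=N\theta_j/2\pi$, extended by $x_{j+N}=x_j+N$. The spacings $s_j=x_{j+1}-x_j$ form a stationary sequence with mean one. With $V_N(k)=\Var(x_k-x_0)$, stationarity gives
\begin{equation}\label{sd}
\Cov_N(s_0,s_k)=\tfrac12\big(V_N(k+1)-2V_N(k)+V_N(k-1)\big),\qquad 1\le k\le N-1 .
\end{equation}

As $N\to\infty$ the scaled ensemble converges to the ${\rm Sine}_\beta$ process of unit density \cite{KS09,VV09,Na14}. The correlation functions are locally bounded and the spacings have bounded moments, uniformly in $N$ (see Appendix A). Hence the spacings converge, in law and with all moments, to those of ${\rm Sine}_\beta$ conditioned to have a point at the origin. A subscript $\infty$ will refer to this limit.

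In his numerical study of the Riemann zeros, Odlyzko \cite{Od87} recorded an unpublished conjecture of Dyson for $\beta=2$. Its form for general $\beta$ is
\begin{equation}\label{dyson}
\Cov_\infty(s_0,s_k)\sim-\frac1{\beta\pi^2k^2},\qquad k\to\infty
\end{equation}
(see \cite{B81,RTK23}). The classical argument for (\ref{dyson}) starts from the relation proposed by French, Mello and Pandey \cite{FMP78},
\begin{equation}\label{sixth}
\Sigma^2_\infty(k)-V_\infty(k)\to\tfrac16 ,
\end{equation}
where $\Sigma^2(w)$ is the variance of the number of points in an interval of length $w$. Substituting the logarithmic growth of $\Sigma^2_\infty$ in (\ref{sd}) then suggests (\ref{dyson}). This is not a proof even if (\ref{sixth}) is granted, since (\ref{sd}) calls for $V_\infty(k)$ to accuracy $o(k^{-2})$.

For the CUE, Riser, Tian and Kanzieper \cite{RTK23} used a Painlev\'e V formula for the power spectrum to obtain
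\begin{equation}\label{rtk}
\Cov_\infty(s_0,s_k)\Big|_{\beta=2}=-\frac1{2\pi^2k^2}-\frac3{2\pi^4k^4}\Big(\log2\pi k+\gamma-\frac{11}6\Big)+o(k^{-4}),
\end{equation}
where $\gamma$ is Euler's constant. Only even powers of $1/k$ appear in (\ref{rtk}). We will show that this persists to all orders and for all $\beta$.

\subsection{Relationship to earlier work}
Tian, Riser and Kanzieper \cite{TRK26} recently proved (\ref{sixth}) for $\beta=2$, by way of a sum rule for the covariances. For general $\beta$, Forrester and Witte \cite{FW24} derived the small frequency form of the power spectrum, and the first terms of the large $k$ expansion of the covariance, from the asymptotic form of the characteristic function of a counting statistic. We know of no earlier proof of (\ref{dyson}), with control of the errors, for any $\beta\ne2$.

Spacing correlations have also been studied through the Helffer--Sj\"ostrand representation. Erd\H os and Yau \cite{EY15} obtained decay estimates for local log-gases which suffice for gap universality. For the circular Riesz gas with exponent $0<s<1$, Boursier \cite{Bo22} bounded the covariance of functions of two spacings by $k^{s-2+o(1)}$ and showed this exponent to be sharp. That work excludes the logarithmic case $s=0$ and does not give asymptotic constants.

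At fixed positions, rather than fixed labels, Dumaz and Malvy \cite{DM26} proved polynomial decay of correlations for ${\rm Sine}_\beta$. Assiotis \cite{As26} found the leading asymptotics of the pair correlation, starting from differential equations of Qu and Valk\'o \cite{QV25}. Fisher--Hartwig asymptotics for general $\beta$ are proved in \cite{CMNN26}. The problem at fixed labels is a different one, as it involves the correlation functions of all orders at once. The answers differ too: for $\beta>2$ the truncated pair correlation oscillates and decays only as $r^{-4/\beta}$ \cite{As26}.

The form of Proposition \ref{Pgen} was suggested by the work of Forrester and Shen \cite{FS25} on finite size corrections. They continue the integer $N$ to real values, and use evenness in $N$ to explain why bulk expansions proceed in powers of $1/N^2$. They also show that the first correction to a limiting quantity $P(s)$ is a derivative of that limit,
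\begin{equation}\label{fs}
-\frac1{6\beta N^2}\frac{d^2}{ds^2}\big(s^2P(s)\big).
\end{equation}
This is done for spacing distributions when $\beta=1,2,4$, and for the two-point function when $\beta$ is even, the latter by Aomoto's method of integration by parts \cite{Ao87}. Our expansions have a similar structure, with the separation $k$ in the role of $N$, and with independence as the limit to be corrected.

The continuation in $k$ uses known objects. They are the spectral weights of Killip and Nenciu \cite{KN04}, and the inverse of the Pr\"ufer phase of Killip and Stoiciu \cite{KS09}. Its stationarity is in substance known from the work of Valk\'o and Vir\'ag on Palm measures \cite{VV23}; see also \cite{NV21}. A direct proof is included.

\subsection{Summary of results}
All results hold for every $\beta>0$. In Section \ref{S2} the label of an eigenvalue is continued to real values, and an exact finite $N$ identity is obtained by integration by parts.

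In Section \ref{S3} this identity is applied to approximate solutions of a linear differential equation. Proposition \ref{Pfin} proves Dyson's conjecture in the form (\ref{covN}), which is uniform in $N$ and $k$. Proposition \ref{Pall} gives the expansion in $1/k^2$ to all orders, together with the generalisation (\ref{cov2}) of (\ref{rtk}). The relation (\ref{sixth}) is Proposition \ref{Psix}, and Corollary \ref{Cps} concerns sum rules and the power spectrum.

Section \ref{S4} treats general smooth functions of two groups of spacings, to leading order and in the bulk limit. The result, Proposition \ref{Pgen}, is a differential relation of the same type as (\ref{fs}). The a priori bounds used throughout are proved in Appendix A.

\section{Continuation in the eigenvalue label}\label{S2}
\subsection{Definition and stationarity}
We take $N\ge5$ and use the notation
\begin{equation}\label{not}
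\kappa=\frac\beta2,\quad \nu=\frac1{\beta\pi^2},\quad \varepsilon=\frac\pi N,\quad
d(w)=\frac{\sin\varepsilon w}{\varepsilon},\quad c(w)=\varepsilon\cot\varepsilon w,\quad \sigma(u)=\frac{\sin^2\pi u}{\pi^2}.
\end{equation}
Thus $c=(\log d)'$ and $c'=-d^{-2}=-(c^2+\varepsilon^2)$. On $[0,N]$ the function $d(w)$ lies between $\frac2\pi\min(w,N-w)$ and $\min(w,N-w)$. Constants may depend on $\beta$, on fixed orders of expansion and on fixed test functions, but never on $N$, $k$, $u$ or $w$. The $L^r$ norm of a random variable is written $\|\cdot\|_r$.

Let $p_0,\dots,p_{N-1}>0$ be independent of the eigenvalues, with density proportional to $\prod_jp_j^{\kappa-1}$ on the simplex $\sum_jp_j=N$, and extend them periodically. The function
$$
f(x)=\sum_{j=0}^{N-1}p_j\,c(x-x_j)
$$
decreases from $+\infty$ to $-\infty$ on each interval $(x_j,x_{j+1})$. We can therefore define an increasing function $x(u)$ of a real variable by
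\begin{equation}\label{xu}
x(j)=x_j\quad(j\in\mathbb Z),\qquad f(x(u))=\pi\cot\pi u\quad(u\notin\mathbb Z).
\end{equation}
Near $x_j$ we have $1/f(x)=(x-x_j)/p_j+\cdots$. Hence $x(u)$ is smooth in $u$ and in the data $(x_j,p_j)$, and $x'(j)=p_j$. Set
$$
W(u)=x(u)-x(0),\qquad y_j=x(u+j),\qquad q_j=x'(u+j).
$$

\begin{prop}\label{Pstat}
For each real $u$, the function $x(u+\cdot)-x(u)$ has the same law as $W$. Furthermore $\sum_{j=0}^{N-1}q_j=N$, and
\begin{equation}\label{gold}
\frac{dy_j}{du}=q_j,\qquad \frac{dq_j}{du}=2q_j\sum_{l\ne j}q_l\,c(y_j-y_l),
\end{equation}
where the sum is over labels modulo $N$.
\end{prop}

\begin{proof}
The function $B=(f+i\pi)/(f-i\pi)$ is rational of degree $N$ in $e^{2\pi ix/N}$, and $B(x(v))=e^{2\pi iv}$. Since $f\to\mp i\pi$ as ${\rm Im}\,x\to\pm\infty$, the same limits hold for
$$
f_u=i\pi\,\frac{B+e^{2\pi iu}}{B-e^{2\pi iu}}.
$$
We have $f_u(x(u+v))=\pi\cot\pi v$. So $f_u$ has a simple pole with residue $q_j$ at each $y_j$, and by its degree it has no others. Thus $f_u-\sum_jq_jc(\cdot-y_j)$ is constant. Comparing the two limits shows that the constant is zero and that $\sum_jq_j=N$. It follows that $x(u+\cdot)$ is the function (\ref{xu}) built from the data $(y_j,q_j)$. Equating constant terms in $f_u(x(u+v))=\pi\cot\pi v$ at $v=j$ gives (\ref{gold}).

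The flow (\ref{gold}), a trigonometric form of Calogero's goldfish system \cite{Ca01}, therefore exists for all $u$. It commutes with translations of the $y_j$ and conserves $\sum_jq_j$. Its divergence with respect to the density $\prod_{j<l}|d(y_l-y_j)|^{2\kappa}\prod_jq_j^{\kappa-1}$ is
$$
2\kappa\sum_{j\ne l}(q_j+q_l)\,c(y_j-y_l),
$$
which vanishes because $c$ is odd. By Liouville's theorem the joint law of the spacings and weights is preserved.
\end{proof}

\subsection{Integration by parts}
Introduce the vector fields $\mathcal V_i=p_i(\partial_{p_i}-N^{-1}\sum_lp_l\partial_{p_l})$, which act on the weights with the eigenvalues held fixed. Put
\begin{equation}\label{a}
a(w,u)=\frac1\kappa\Big(\sigma(u)c(w)-\frac{\sigma'(u)}{2N}\Big)=\nu\big(c(w)(1-\cos2\pi u)-\varepsilon\sin2\pi u\big).
\end{equation}

\begin{prop}\label{Pibp}
If $H$ is continuously differentiable in the weights, and $H$ and $\mathcal V_iH$ are integrable, then
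\begin{equation}\label{ibp}
\kappa\,\E[(p_i-1)H]=\E[\mathcal V_iH].
\end{equation}
Moreover
\begin{equation}\label{Vx}
\mathcal V_i\,x(u)=\kappa\,p_i\,x'(u)\,a(x(u)-x_i,u),\qquad u\notin i+N\mathbb Z .
\end{equation}
\end{prop}

\begin{proof}
Write $p_j=N\zeta_j/\sum_l\zeta_l$, where the $\zeta_j$ are independent gamma variables of shape $\kappa$. Then $\mathcal V_i=\zeta_i\partial_{\zeta_i}$, and integration by parts in $\log\zeta_i$ gives $\E[\mathcal V_iH]=\E[(\zeta_i-\kappa)H]$. The sum $\sum_l\zeta_l$ has mean $\kappa N$ and is independent of the weights, which gives (\ref{ibp}).

For non-integer $u$, apply $\mathcal V_i$ to (\ref{xu}). Since $\mathcal V_if(x)=p_i(c(x-x_i)-f(x)/N)$ and $f'(x(u))x'(u)=-1/\sigma(u)$, we obtain (\ref{Vx}). At integer $u$ both sides vanish.
\end{proof}

These facts combine into an identity for the operator
$$
\mathcal L=\partial_w+\partial_u+a(w,u)\,\partial_u^2 .
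$$

\begin{prop}\label{Pdyn}
Let $\phi(w,u)$ be smooth on $[0,N]^2$ and vanish for $w$ near $0$ and near $N$. Then for integers $0\le k\le N$
\begin{equation}\label{dyn}
\E\,\phi(W(k),k)=\int_0^k\E\big[p_0q_0\,(\mathcal L\phi)(W(u),u)\big]\,du .
\end{equation}
\end{prop}

\begin{proof}
Let $K(w,u)=\int_0^w\phi_u(w',u)\,dw'$ and $Y(u)=\E[p_0\phi+(p_0-1)K]$, all functions being evaluated at $(W(u),u)$. Since $p_0,q_0\le N$ we may differentiate under the expectation, obtaining
$$
Y'(u)=\E[p_0q_0(\phi_w+\phi_u)]+\E[(p_0-q_0)\phi_u]+\E[(p_0-1)K_u].
$$
The middle term is minus the derivative at $v=0$ of $\E\,K(x(u+v)-x(v),u)$, and so vanishes by Proposition \ref{Pstat}. By Proposition \ref{Pibp} the last term equals $\E[p_0q_0\,a\,\phi_{uu}]$. Finally $Y(0)=0$, and $Y(k)=\E\,\phi(W(k),k)$ because $W(k)$ is independent of $p_0$.
\end{proof}

\begin{remark}
As $N\to\infty$ the coefficient $a$ tends to $\sigma(u)/(\kappa w)$. After a change of variables, $\mathcal L$ is then the space-time generator of the phase diffusion of \cite{KS09}. For finite $N$ the coefficient changes sign, so there is no such diffusion, but (\ref{dyn}) is all that we need.
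\end{remark}

\section{Large $k$ expansion of the spacing covariance}\label{S3}
\subsection{Approximately conserved quantities}
We seek approximate solutions of $\mathcal L\phi=0$ in the form $\phi=e^{t(w-u)-I(w;t)}\,r(w,u;t)$, with $r$ periodic in $u$. For such $\phi$,
\begin{equation}\label{Lphi}
\mathcal L\phi=e^{t(w-u)-I}\big(\partial_wr+\partial_ur+a(\partial_u-t)^2r-(\partial_wI)\,r\big).
\end{equation}
By the \emph{degree} of a monomial we mean its total degree in $c=c(w)$ and $\varepsilon$. Multiplication by $a$ raises the degree by one, as does $\partial_w=-(c^2+\varepsilon^2)\partial_c$. A monomial of degree $n$ is $O(d^{-n})$.

Set $r_0=1$, and define $\Lambda_n(w;t)$ and $r_n(w,u;t)$ for $n\ge1$ by
\begin{equation}\label{rec}
\partial_ur_n=\sum_{j=1}^n\Lambda_jr_{n-j}-\partial_wr_{n-1}-a(\partial_u-t)^2r_{n-1},\qquad r_n|_{u=0}=0 .
\end{equation}
Here $\Lambda_n$ is chosen so that the right-hand side has mean zero over a period in $u$. In particular $\Lambda_1=\nu t^2c$.

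By induction, $\Lambda_n$ and $r_n$ are polynomials in $t,c,\varepsilon$, homogeneous of degree $n$ and divisible by $t^2$. The coefficients of $r_n$ are trigonometric polynomials in $2\pi u$ which vanish at the integers. Under $(c,u,t)\mapsto(-c,-u,-t)$ each of $a$, $\partial_w$ and $\partial_u$ changes sign. Hence, again by induction, $r_n$ is unchanged and $\Lambda_n$ changes sign.

Put $I_1=\nu t^2\log d(w)$, and $I_n=\int_{N/2}^w\Lambda_n\,dw$ for $n\ge2$. Then
\begin{equation}\label{par}
I_n(N-w;-t)=I_n(w;t),\qquad \partial_w^iI_n=O(d^{\,1-n-i})\quad(n+i\ge2),
\end{equation}
where bounds are understood for each coefficient in $t$. For a fixed $M$ take $I=\sum_{n=1}^MI_n$ and $r=\sum_{n=0}^Mr_n$, and write $\phi=\sum_{j\ge0}\phi_jt^j/j!$. Let $\chi(w)=\chi(N-w)$ be a smooth cutoff of fixed shape, equal to $0$ on $[0,1]$ and to $1$ on $[2,N-2]$.

\begin{prop}\label{Pcons}
Let $2\le J<M$. There are numbers $\mu_0=1,\mu_1,\dots,\mu_J$, bounded in $N$ and zero for odd index, such that for $j\le J$ and $1\le k\le N-1$
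\begin{equation}\label{cons}
\E\,(\chi\phi_j)(W(k),k)=\mu_j+O\big(d(k)^{j/2-M}\big).
\end{equation}
\end{prop}

\begin{proof}
By (\ref{rec}), the bracket in (\ref{Lphi}) contains only monomials of degree greater than $M$. Therefore on $[0,N]^2$
$$
|\mathcal L(\chi\phi_j)|\le C\big(|w-u|+\log(2+d(w))\big)^j(1+d(w))^{-M-1}.
$$
By Proposition \ref{PA}(ii), the event $|W(u)-u|>(1+d(u))/2$ has probability $O((1+d(u))^{-A})$ for every $A$. Off this event, $1+d(W(u))$ is comparable to $1+d(u)$. H\"older's inequality now gives
\begin{equation}\label{L2}
\big\|p_0q_0\,\mathcal L(\chi\phi_j)(W(u),u)\big\|_2\le C(1+d(u))^{j/2-M-1}.
\end{equation}
So (\ref{cons}) follows from (\ref{dyn}), with the bounded constant
\begin{equation}\label{mu}
\mu_j=\int_0^{N/2}\E\big[p_0q_0\,\mathcal L(\chi\phi_j)(W(u),u)\big]\,du .
\end{equation}
As $\phi_0=1$, the same tail bound allows us to take $\mu_0=1$ instead.

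At integer $u$ we have $r=1$, so (\ref{par}) gives $\phi_j(N-w,N-k)=(-1)^j\phi_j(w,k)$. Also $W(N-k)$ has the law of $N-W(k)$. Comparing (\ref{cons}) at $k=\lfloor N/2\rfloor$ and at $N-k$ shows that $\mu_j=O(N^{j/2-M})$ for odd $j$. These constants may thus be replaced by zero.
\end{proof}

We convert this into a recurrence for the moments $m_j=\E\,h^j$ of $h=W(k)-k$. Here $m_1=0$ and $m_2=V_N(k)$. By Proposition \ref{PA}(ii), $m_j=O(d^{j/2})$ with $d=d(k)$. Let
$$
b_i=\frac1{i!}\,e^{I}\,\partial_w^i\,e^{-I}\Big|_{w=k},\qquad \mu(t)=\sum_{j\le J}\frac{\mu_jt^j}{j!}.
$$
For $i\ge1$ the polynomial $b_i$ is divisible by $t^2$, and its monomials have degree at least $i$.

Suppose $d\ge4$. On the event $|h|\le d/2$ we have $\chi(k+h)=1$, and by Taylor's theorem
$$
e^{I(k;t)}\phi(k+h,k)=e^{th}\Big(1+\sum_{i=1}^{2M-1}b_ih^i+O(|h/d|^{2M})\Big).
$$
The complementary event contributes less than any power of $1/d$ to the expectation of each coefficient. The coefficient of $t^j$ in $e^{I(k;t)}$ is $O(\log^{j/2}d)$. Hence (\ref{cons}) gives, for $j\le J$,
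\begin{equation}\label{mom}
\frac{m_j}{j!}=[t^j]\bigg(e^{I(k;t)}\mu(t)-\sum_{i=1}^{2M-1}b_i\sum_{l=0}^{j-2}\frac{m_{i+l}\,t^l}{l!}\bigg)+O(d^{\,j/2-M}),
\end{equation}
where $[t^j]$ extracts a coefficient.

This recurrence determines $m_2$ to any accuracy. Given an integer $A\ge4$, take $J=2A$ and $M=2J$. Start from (\ref{mom}) with $j=2$. Substitute (\ref{mom}) repeatedly in each term of the form (monomial of degree $n$)$\,\times m_j$ for which $n<J$. A substitution raises $n$ by some $n'\ge1$, and raises $j$ by at most $n'-2$. Thus $j\le n$ in every term, and the process ends. The terms that still contain a moment have $n\ge J$, and so are $O(d^{-n+n/2})=O(d^{-A})$. We conclude that
\begin{equation}\label{v}
V_N(k)=v(k)+O(d(k)^{-A}),
\end{equation}
where $v$ is a polynomial, with coefficients independent of $N$, in $c$, $\varepsilon$, $\log d$, the $\mu_j$ and the coefficients of $I_2,\dots,I_M$.

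\subsection{Dyson's conjecture at finite $N$}
With $\psi'$ the trigamma function, define
\begin{equation}\label{lam}
\lambda_\beta=\gamma+\sum_{j=1}^\infty\Big(\kappa\,\psi'(1+\kappa j)-\frac1j\Big).
\end{equation}
We will use the Morris integral \cite[Eq.~(4.4)]{Fo10}. With $z_j=e^{2\pi i\vartheta_j}$ and $b,b'\ge0$, it states
\begin{multline}\label{morris}
\mathcal M_n(b,b'):=\int_{[-1/2,1/2]^n}\prod_{j=1}^ne^{\pi i\vartheta_j(b-b')}|1+z_j|^{b+b'}\prod_{j<l}|z_l-z_j|^{2\kappa}\,d\vartheta\\
=\prod_{j=0}^{n-1}\frac{\Gamma(\kappa j+b+b'+1)\,\Gamma(\kappa(j+1)+1)}{\Gamma(\kappa j+b+1)\,\Gamma(\kappa j+b'+1)\,\Gamma(\kappa+1)}.
\end{multline}

\begin{prop}\label{Pfin}
Uniformly in $N$ and $1\le k\le N-1$, with $d=(N/\pi)\sin(\pi k/N)$,
\begin{align}
\Cov_N(s_0,s_k)&=-\frac1{\beta N^2\sin^2(\pi k/N)}+O\Big(\frac{\log(2+d)}{d^4}\Big),\label{covN}\\
V_N(k)&=\frac2{\beta\pi^2}\big(\log2\pi d+\lambda_\beta\big)+O\Big(\frac1N+\frac{\log(2+d)}{d^2}\Big).\label{VN}
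\end{align}
In particular (\ref{dyson}) holds for every $\beta>0$.
\end{prop}

\begin{proof}
For bounded $d$ both estimates follow from Proposition \ref{PA}(ii), so let $d$ be large. Put $g_n=[t^2]r_n$ and $\alpha_n=[t^2]\Lambda_n$. Then (\ref{rec}) reads
\begin{equation}\label{g}
\partial_ug_1=\nu c-a,\qquad \partial_ug_n=\alpha_n-\partial_wg_{n-1}-a\,\partial_u^2g_{n-1}\quad(n\ge2).
\end{equation}
Thus $g_1=\frac\nu{2\pi}\big(c\sin2\pi u+\varepsilon(1-\cos2\pi u)\big)$. Both $\partial_wg_1$ and $a\,\partial_u^2g_1=-\partial_u(a^2/2)$ have mean zero in $u$, so $\alpha_2=0$.

In (\ref{mom}) with $j=2$ we have $[t^2]b_i=-\partial_w^i[t^2]I/i!$. Since $m_1=0$, the iteration gives
\begin{equation}\label{v2}
v=\mu_2+2\nu\log d+2[t^2]I_3-\frac{\nu(\mu_2+2\nu\log d)}{d^2}+R,\qquad \partial_w^iR=O(d^{-3-i}\log^Cd).
\end{equation}
Substitute (\ref{v}) and (\ref{v2}) in (\ref{sd}). The term $2\nu\log d$ contributes $-\nu/d^2+O(d^{-4})$, and all the others contribute $O(d^{-4}\log d)$. This is (\ref{covN}).

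It remains to find $\mu_2$. Let $\xi_k=x_k-k$, and let $\bar\xi$ be its average over a period. By stationarity, $N^{-1}\sum_{k=1}^{N-1}V_N(k)=2\,\E(\bar\xi-\xi_0)^2$. Taking $\theta_0=0$ we have $2\pi(\bar\xi-\xi_0)=\sum_{k=1}^{N-1}(\theta_k-\pi)$. So for small real $z$
$$
\E\,e^{2\pi iz(\bar\xi-\xi_0)}=\frac{\mathcal M_{N-1}(\kappa+z,\kappa-z)}{\mathcal M_{N-1}(\kappa,\kappa)}=\prod_{j=1}^{N-1}\frac{\Gamma(1+\kappa j)^2}{\Gamma(1+\kappa j+z)\,\Gamma(1+\kappa j-z)}.
$$
The coefficient of $z^2$ gives
$$
\frac1N\sum_{k=1}^{N-1}V_N(k)=\frac1{\pi^2}\sum_{j=1}^{N-1}\psi'(1+\kappa j)=2\nu(\log N+\lambda_\beta)+O(N^{-1}).
$$
On the other hand $\prod_{k=1}^{N-1}2\sin(\pi k/N)=N$, so by (\ref{v}) and (\ref{v2}) the same average equals $\mu_2+2\nu\log(N/2\pi)+O(N^{-1})$. Hence
\begin{equation}\label{mu2}
\mu_2=2\nu(\log2\pi+\lambda_\beta)+O(N^{-1}),
\end{equation}
and (\ref{VN}) follows.
\end{proof}

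\subsection{Evenness of the expansion in $k$}

\begin{prop}\label{Pall}
There are polynomials $P_l$ and $Q_l$ depending on $\beta$, of degrees at most $l$ and $l-1$ respectively, such that as $k\to\infty$
\begin{equation}\label{all}
V_\infty(k)\sim2\nu(\log2\pi k+\lambda_\beta)+\sum_{l=1}^\infty\frac{P_l(\log k)}{k^{2l}},\qquad
\Cov_\infty(s_0,s_k)\sim-\frac\nu{k^2}+\sum_{l=2}^\infty\frac{Q_l(\log k)}{k^{2l}}.
\end{equation}
Explicitly,
\begin{multline}\label{cov2}
\Cov_\infty(s_0,s_k)=-\frac1{\beta\pi^2k^2}\\
-\frac6{\beta^2\pi^4k^4}\Big(\log2\pi k+\lambda_\beta+\frac{\beta\pi^2}{12}-\frac56-\frac{(\beta+2)^2}{4\beta}\Big)+O\Big(\frac{\log^2k}{k^6}\Big).
\end{multline}
\end{prop}

\begin{proof}
In (\ref{v}) let $N\to\infty$ with $k$ fixed, along a subsequence on which the $\mu_j$ converge. Then $\varepsilon\to0$, $c\to1/k$ and $d\to k$. For $n\ge2$, dominated convergence gives
$$
I_n(k;t)\to-\frac{k^{1-n}}{n-1}\,\Lambda_n\big|_{c=1,\,\varepsilon=0}.
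$$
Hence $V_\infty(k)$ is a polynomial in $1/k$ and $\log k$, up to $O(k^{-A})$. As $A$ is arbitrary, and the coefficients of such an expansion are unique, a complete asymptotic expansion exists.

Regard $\log k$ as a separate variable, and apply $(k,t)\mapsto(-k,-t)$. By the symmetry of $\Lambda_n$, the limit of $I$ is unchanged and that of $b_i$ is multiplied by $(-1)^i$. Also $\mu(t)$ is even. Iteration of (\ref{mom}) therefore produces in $m_j$ only powers $k^{-n}$ with $n\equiv j$ modulo $2$.

The coefficient of $k^{0}$ in $m_j$ has degree at most $j/2$ in $\log k$. For $n\ge1$, induction on $n$ in (\ref{mom}) shows that the coefficient of $k^{-n}$ has degree at most $(j+n-2)/2$, because $t^2$ divides $I$ and each $b_i$. Taking $j=2$ proves the first expansion in (\ref{all}). The second follows from (\ref{sd}), since a central second difference involves only even derivatives.

For (\ref{cov2}) we continue (\ref{g}) with $\varepsilon=0$, so that $c'=-c^2$. This gives
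$$
g_2=c^2\Big(\frac\nu{4\pi^2}(1-\cos2\pi u)+\frac{\nu^2}2(1-\cos2\pi u)^2\Big).
$$
The mean of $\partial_wg_2$ is $-2c^3(\nu/4\pi^2+3\nu^2/4)$, and the mean of $a\,\partial_u^2g_2$ is $-c^3(\nu^2/2+2\pi^2\nu^3)$. Adding these,
$$
\alpha_3=-2\tau c^3,\qquad \tau=\frac\nu{4\pi^2}\Big(1+\frac2\beta\Big)^2 .
$$
With $L=\log2\pi k+\lambda_\beta$, equations (\ref{v2}), (\ref{mu2}) and (\ref{all}) now give
$$
V_\infty(k)=2\nu L+\frac{2\tau-2\nu^2L}{k^2}+O\Big(\frac{\log^2k}{k^4}\Big).
$$
By (\ref{sd}), $Q_2=-\nu/2+6\tau-\nu^2(6L-5)$, which is (\ref{cov2}).
\end{proof}

\begin{cor}\label{Cps}
Write $C_k=\Cov_\infty(s_0,s_k)$. We have
$$
\sum_{k=1}^\infty k\Big(C_k+\frac\nu{k^2}\Big)=\nu(1+\gamma-\lambda_\beta-\log2\pi),\qquad
\sum_{k\in\mathbb Z}C_ke^{ik\omega}=\frac{|\omega|}{\beta\pi}+O(\omega^2)\quad(\omega\to0).
$$
\end{cor}

\begin{proof}
Since $V_\infty(n)=\sum_{|k|<n}(n-|k|)C_k$ is $o(n)$, we have $\sum_kC_k=0$. Hence
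$$
V_\infty(n)=-2\sum_{k=1}^nkC_k-2n\sum_{k>n}C_k ,
$$
and the first formula results from comparing constant terms as $n\to\infty$. The Fourier sum equals $-2\sum_{k\ge1}C_k(1-\cos k\omega)$. The second formula then follows from (\ref{cov2}) and $\sum_{k\ge1}k^{-2}(1-\cos k\omega)=\pi|\omega|/2-\omega^2/4$.
\end{proof}

\begin{remark} ${}$\\
1.~For $\beta=2$ the series (\ref{lam}) gives $\lambda_2=\gamma+1-\pi^2/6$. Then (\ref{cov2}) reduces to (\ref{rtk}), including the constant $-11/6$. This is an independent check, as no Painlev\'e theory has been used.\\
2.~Dividing the Fourier sum by $4\sin^2(\omega/2)$ gives the power spectrum of the levels \cite{RTK23}. This is therefore $1/(\beta\pi|\omega|)+O(1)$, which is the $1/f$ law of \cite{R02,FW24}.
\end{remark}

\subsection{The $1/6$ formula}

\begin{prop}\label{Psix}
As $d(w)\to\infty$ with $0<w<N$, uniformly in $N$,
$$
\Sigma_N^2(w)=\frac2{\beta\pi^2}\big(\log2\pi d(w)+\lambda_\beta\big)+\frac16+o(1).
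$$
In particular (\ref{sixth}) holds for every $\beta>0$.
\end{prop}

\begin{proof}
By symmetry we may suppose $w\le N/2$. Let $\Psi$ be the inverse function of $W$, and let $\widehat\E[\,\cdot\,]=\E[p_0\,\cdot\,]$. This is an expectation, since $\E\,p_0=1$.

Place the left endpoint of an interval of length $w$ uniformly on the circle, and write it as $x(v)$. The length element is $x'(v)\,dv$. Proposition \ref{Pstat} then shows that the number of points in the interval has the law of $\lfloor\Psi(w)+U\rfloor$ under $\widehat\E$, where $U$ is independent and uniform on $(0,1)$. Given $\Psi(w)$, this variable has mean $\Psi(w)$ and variance $\{\Psi(w)\}(1-\{\Psi(w)\})$, with braces denoting the fractional part. The Fourier series of the latter gives
\begin{equation}\label{nv}
\Sigma_N^2(w)=\widehat\E(\Psi(w)-w)^2+\frac16-\sum_{n=1}^\infty\frac{\widehat\E\cos2\pi n\Psi(w)}{\pi^2n^2}.
\end{equation}

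Next use (\ref{dyn}) with $k=N$ for $\eta(w)\phi(w,u)$, where $\eta$ is a test function on $(0,N)$, and change variables to $w=W(u)$. This shows that for every smooth $\phi$
\begin{equation}\label{dw}
\frac d{dw}\widehat\E\,\phi(w,\Psi(w))=\widehat\E\,(\mathcal L\phi)(w,\Psi(w)),\qquad0<w<N .
\end{equation}
Applied to $\chi\phi_2$, it gives for $w\ge2$
$$
\widehat\E\,\phi_2(w,\Psi(w))=\int_0^N\E\big[p_0q_0\,\mathcal L(\chi\phi_2)(W(u),u)\,\mathbf 1_{W(u)\le w}\big]\,du .
$$
By (\ref{L2}), the range $w/2\le u\le N-w/2$ contributes $o(1)$. Outside an event of probability $o(1)$, the indicator is $1$ for all $u<w/2$ and $0$ for all $u>N-w/2$. So by (\ref{L2}) and (\ref{mu}) the integral is $\mu_2+o(1)$. Since $\phi_2=(w-u)^2-2\nu\log d+O(1/d)$ uniformly in $u$, the first term in (\ref{nv}) is $2\nu\log d+\mu_2+o(1)$.

Finally apply (\ref{dw}) to the approximate solution with $M=1$ and $t=-2\pi in$. This is
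$$
\phi=e^{2\pi in(u-w)}d(w)^\alpha(1+r_1),\qquad\alpha=4n^2/\beta,
$$
and it satisfies $\mathcal L\phi=O(d^{\alpha-2})$ uniformly in $u$. Integrating from $1$ to $w$, we find for fixed $n$
$$
\big|\widehat\E\,e^{2\pi in\Psi(w)}\big|\le\frac Cw+\frac C{w^\alpha}\Big(1+\int_1^wz^{\alpha-2}\,dz\Big)\to0 .
$$
By dominated convergence the sum in (\ref{nv}) tends to zero, and (\ref{mu2}) completes the proof.
\end{proof}

\section{Functional form of the $1/k^2$ term for general observables}\label{S4}
Fix $\ell\ge1$. Let $\mathcal C^r$ be the class of functions of $(s_0,\dots,s_{\ell-1})\in[0,\infty)^\ell$ whose derivatives of orders $0$ to $r$ are continuous and polynomially bounded. We also view $F\in\mathcal C^1$ as a translation invariant function of $x_0,\dots,x_\ell$, with partial derivatives $\partial_iF$. Then $\sum_i\partial_iF=0$, and the generator of dilations is
$$
DF=\sum_js_j\frac{\partial F}{\partial s_j}=\sum_i(x_i-x_0)\,\partial_iF .
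$$

\subsection{An estimate for derivatives in the label}
Let $\mathcal O_0=\mathcal C^1$, and let $\mathcal O_1$ consist of the linear forms in $p_0,\dots,p_\ell$ with coefficients in $\mathcal C^1$. For a function $B$ of the $x_j$ and $p_j$, write $B[u]$ for its value when these are replaced by $y_j$ and $q_j$. A dot denotes $d/du$. Define
$$
F_r=\sum_ip_i(x_i-x_0)^r\,\partial_iF,\qquad \langle A,B\rangle_n(u)=\E\big[A[0]\,B[u]\,W(u)^{-n}\big].
$$
Thus $F_0=\dot F$, and $F_r\in\mathcal O_1$ when $F\in\mathcal C^2$. Differentiation and Proposition \ref{Pstat} give respectively
\begin{equation}\label{rules}
\frac d{du}\langle A,B\rangle_n=\langle A,\dot B\rangle_n-n\langle A,p_0B\rangle_{n+1},\qquad
\langle A,B\rangle_n(u)=(-1)^n\langle B,A\rangle_n(-u).
\end{equation}

In this section $k$ is large, $N\ge k^4$ and $k\le|u|\le k+1$. Every expression below is a sum of products of three kinds of factor. The first kind has all moments bounded. The second consists of negative powers of the distances between the two groups of points, measured either way round the circle. The third is $\dot q_j$, which occurs at most once in each product. By Proposition \ref{PA} and H\"older's inequality such products are integrable, and each power of $1/(y_j-x_i)$ or $1/(N-|y_j-x_i|)$ contributes $O(1/k)$ or $O(1/N)$ respectively. Error terms are to be read in this sense. The same bounds, with Fubini's theorem, justify the differentiation in (\ref{rules}).

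Write $g(u)=\Ow(k^{-n})$ if
$$
\int_0^1\eta(v)\,g(\pm(k+v))\,dv=O(k^{-n})\quad\text{for each fixed }\eta\in C^\infty[0,1].
$$
This property is preserved by multiplication by $\sigma$ or $\sigma'$. It is also preserved by the operator $\sigma\,d/du$. Indeed $\sigma$ vanishes at the integers, so integration by parts in $u$ leaves no boundary terms.

\begin{prop}\label{Pweak}
For $F\in\mathcal C^1$, $B\in\mathcal O_0\cup\mathcal O_1$ and fixed $n\ge0$, both $\langle\dot F,B\rangle_n$ and $\langle B,\dot F\rangle_n$ are $\Ow(k^{-n-2})$.
\end{prop}

\begin{proof}
For $0<|w|<N$, the function $c(w)-1/w$ is $O(1/(N-|w|))$ and its derivative is $O(1/(N-|w|)^2)$. So (\ref{Vx}) and its derivative in $u$ give
\begin{equation}\label{Vy}
\mathcal V_iy_j=\frac{\sigma p_iq_j}{y_j-x_i}+O(N^{-1}),\qquad
\mathcal V_iq_j=\frac d{du}\Big(\frac{\sigma p_iq_j}{y_j-x_i}\Big)+O(N^{-1}).
\end{equation}
Now $1/(y_j-x_i)=1/W+O(k^{-2})$, and its derivative in $u$ is $O(k^{-2})$. For $B\in\mathcal O_\delta$ with $\delta\in\{0,1\}$, the chain rule therefore gives
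\begin{equation}\label{VB}
\mathcal V_iB[u]=\frac{p_i}W\big(\sigma\dot B[u]+\delta\sigma'B[u]\big)+O(k^{-2}),\qquad \mathcal V_iW^{-n}=O(k^{-n-2}).
\end{equation}
By translation invariance, $\dot F=\sum_i(p_i-1)\partial_iF$. Applying (\ref{ibp}), then (\ref{VB}) and (\ref{rules}),
$$
\kappa\langle\dot F,B\rangle_n=\sum_i\E\big[\partial_iF\;\mathcal V_i(B[u]W^{-n})\big]
=\Big(\sigma\frac d{du}+\delta\sigma'\Big)\langle\dot F,B\rangle_{n+1}+O(k^{-n-2}).
$$
Use this twice, ending with the bound $\langle\dot F,B\rangle_{n+2}=O(k^{-n-2})$. That proves the first claim. The second follows from the second identity in (\ref{rules}).
\end{proof}

\subsection{The differential relation}

\begin{prop}\label{Pgen}
For $F,G\in\mathcal C^2$, as $k\to\infty$,
\begin{equation}\label{gen}
\Cov_\infty\big(F(s_0,\dots,s_{\ell-1}),\,G(s_k,\dots,s_{k+\ell-1})\big)
=-\frac{\E_\infty[DF]\;\E_\infty[DG]}{\beta\pi^2k^2}+O\Big(\frac{\sqrt{\log k}}{k^3}\Big).
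\end{equation}
\end{prop}

\begin{proof}
By (\ref{ibp}) and (\ref{Vy}),
\begin{equation}\label{FG}
\kappa\langle\dot F,G\rangle_n=\sigma\sum_i\E\bigg[\frac{p_i\,\partial_iF}{W^n}\Big(\sum_j\frac{q_j\,\partial_jG[u]}{y_j-x_i}-\frac{n\,q_0\,G[u]}{W\,(y_0-x_i)}\Big)\bigg]+O(k^{-n-4}).
\end{equation}
In this we substitute
\begin{equation}\label{geo}
\frac1{y_j-x_i}=\sum_{r=0}^2\frac{\big((x_i-x_0)-(y_j-y_0)\big)^r}{W^{r+1}}+O(k^{-4}).
\end{equation}
Working first to accuracy $O(k^{-n-3})$, we get
$$
\kappa\langle\dot F,G\rangle_n=\sigma\Big(\langle\dot F,\dot G\rangle_{n+1}+\langle F_1,\dot G\rangle_{n+2}-\langle\dot F,G_1\rangle_{n+2}-n\langle\dot F,p_0G\rangle_{n+2}\Big)+O(k^{-n-3}).
$$
The last three brackets are $\Ow(k^{-n-4})$ by Proposition \ref{Pweak}. For the first, (\ref{rules}) and the same proposition give
\begin{equation}\label{dd}
\sigma\langle\dot F,\dot G\rangle_{n+1}=\sigma\frac d{du}\langle\dot F,G\rangle_{n+1}+\Ow(k^{-n-4}),
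\end{equation}
and this is $\Ow(k^{-n-3})$. Hence $\langle\dot F,G\rangle_n=\Ow(k^{-n-3})$ for each $n$. Inserting this improved bound in (\ref{dd}) with $n=0$ shows that $\sigma\langle\dot F,\dot G\rangle_1=\Ow(k^{-4})$.

Now take $n=0$ in (\ref{FG}) and keep all of (\ref{geo}). The terms $r=0,1$ have just been shown to contribute $\Ow(k^{-4})$. The term $r=2$ contributes
$$
\sigma\big(\langle F_2,\dot G\rangle_3-2\langle F_1,G_1\rangle_3+\langle\dot F,G_2\rangle_3\big),
$$
in which the outer brackets are $\Ow(k^{-5})$. Let $T(u)=\langle F,G\rangle_0$. Then $T'=-\langle\dot F,G\rangle_0$ by (\ref{rules}), and so
\begin{equation}\label{T}
T(k+1)-T(k)=\frac2\kappa\int_k^{k+1}\sigma\,\langle F_1,G_1\rangle_3\,du+O(k^{-4}).
\end{equation}

We simplify this integral. By (\ref{VN}), $\|W(u)-k\|_2=O(\sqrt{\log k})$, whence
$$
\langle F_1,G_1\rangle_3=k^{-3}\langle F_1,G_1\rangle_0+O(k^{-4}\sqrt{\log k}).
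$$
Next, $F_1-DF=\sum_i(p_i-1)(x_i-x_0)\partial_iF$. So (\ref{ibp}) and (\ref{VB}) give $\langle F_1-DF,B\rangle_0=O(1/k)$ for $B\in\mathcal O_0\cup\mathcal O_1$. Using this in each argument in turn,
$$
\langle F_1,G_1\rangle_0=\widetilde T(u)+O(1/k),\qquad \widetilde T(u):=\langle DF,DG\rangle_0 .
$$
Proposition \ref{Pweak} applies to $DF,DG\in\mathcal C^1$, and shows that $\widetilde T'=\Ow(k^{-2})$. An integration by parts then gives $\int_k^{k+1}\sigma\widetilde T\,du=\widetilde T(k)/2\pi^2+O(k^{-2})$. Together with (\ref{T}), these estimates yield
\begin{equation}\label{TT}
T(k+1)-T(k)=\frac{2\nu}{k^3}\,\widetilde T(k)+O(k^{-4}\sqrt{\log k}),\qquad \widetilde T(k+1)-\widetilde T(k)=O(k^{-2}).
\end{equation}

Only integer labels occur in (\ref{TT}), so we may let $N\to\infty$. Both limiting sequences then converge as $k\to\infty$. By Proposition \ref{PA}(i) and (ii), $\Var_\infty(\sum_{k=1}^nB[k])=O(n)$ for $B\in\mathcal C^1$. Taking Ces\`aro means identifies the two limits as $\E_\infty F\,\E_\infty G$ and $\E_\infty[DF]\,\E_\infty[DG]$. Summing the second relation in (\ref{TT}) from $k$ to $\infty$ shows that $\widetilde T(k)$ is within $O(1/k)$ of its limit. Summing the first then gives (\ref{gen}).
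\end{proof}

\begin{remark} ${}$\\
1.~Let $P(s)$ be the limiting spacing density, and let $P^{(k)}(s,s')$ be the joint density of $s_0$ and $s_k$. When tested against products of smooth functions, (\ref{gen}) says that
$$
P^{(k)}(s,s')=P(s)P(s')-\frac1{\beta\pi^2k^2}\,\frac{\partial^2}{\partial s\,\partial s'}\big(ss'P(s)P(s')\big)+o(k^{-2}).
$$
This is the counterpart of (\ref{fs}).\\
2.~The constants in the two formulas are linked, at least heuristically. By (\ref{gen}), distant groups of spacings behave as if each were dilated by a random factor, the factors having Dyson's covariance. For $k\ll N$, the leading term of (\ref{covN}) is $-1/(\beta\pi^2k^2)-1/(3\beta N^2)+\cdots$. A change of $-1/(3\beta N^2)$ in the variance of a dilation factor changes a density $P(s)$, to first order, by exactly (\ref{fs}).\\
3.~We have not obtained an expansion to all orders for general $F$ and $G$. Further steps of the argument bring in higher derivatives of $x(u)$, which Proposition \ref{PA} does not control.
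\end{remark}

\appendix
\section*{Appendix A}
\renewcommand{\thesection}{A}
\setcounter{equation}{0}
\setcounter{prop}{0}
The a priori bounds are collected here. Their proof uses only (\ref{gold}), (\ref{morris}) and standard facts about log-concave measures.

\begin{prop}\label{PA}
The following hold uniformly in $N$, for fixed $r\ge1$.
\begin{enumerate}
\item[(i)] $\Var\Phi\le\beta^{-1}\,\E\sum_js_j^2(\partial\Phi/\partial s_j)^2$ for every $C^1$ function $\Phi$ of $s_0,\dots,s_{N-1}$.
\item[(ii)] $\|s_0\|_r$ and $\|p_0\|_r$ are bounded, and $\|W(u)-u\|_r\le C(1+d(u))^{1/2}$ for $0\le u\le N$.
\item[(iii)] The $n$-point correlation function at unit density satisfies $\rho_n(w_1,\dots,w_n)\le C_n\prod_{j<l}|w_l-w_j|^\beta$. For integers $1\le k\le N$ we have $\|1/W(k)\|_r\le C/k$, provided that $k\ge2r$ or $r<1+\beta$.
\item[(iv)] $\|x''(0)\|_r$ is bounded if $r<\min(2,1+\beta)$.
\end{enumerate}
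\end{prop}

\begin{proof}
(i) The spacings have density proportional to $e^{-H}$ on a simplex, where $H=-\beta\sum_{j<l}\log d(x_l-x_j)$. Each term of $H$ is convex, since $-(\log d)''=d^{-2}$. Keeping only the $N$ neighbouring pairs, and using $d(s)\le s$, shows that the Hessian of $H$ dominates the form $\beta\sum_js_j^{-2}\,ds_j^2$. The Brascamp--Lieb inequality \cite{BL76} states that $\Var\Phi\le\E[\nabla\Phi\cdot({\rm Hess}\,H)^{-1}\nabla\Phi]$ for strictly convex $H$, and (i) follows.

(ii) Marginals of log-concave densities are log-concave \cite{BL76}. Thus $s_0$ is a positive log-concave variable of mean one, and its moments are bounded by absolute constants. The bound on $p_0$ is read off from the moments of the beta distribution.

Let $h=\sum_{j=0}^{k-1}(s_j-1)$. By (i), $\|h\|_2^2\le Ck$. Applying (i) to $h^n$, and then H\"older's inequality, gives
$$
\|h\|_{2n}^{2n}\le\|h\|_n^{2n}+C_nk\,\|h\|_{2n}^{2n-2},\qquad\text{and so}\qquad\|h\|_{2n}^2\le\|h\|_n^2+C_nk .
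$$
Induction over powers of two gives $\|h\|_r\le C\sqrt k$. We may replace $k$ by $N-k$ in this bound, because the spacings sum to $N$. Monotonicity of $W$ extends it to real $u$.

(iii) Let $z_j=e^{2\pi iw_j/N}$. In the integral defining $\rho_n$, apply H\"older's inequality to the $n$ factors $\prod_{l>n}|z_l-z_j|^\beta$, $j=1,\dots,n$. By rotation invariance,
$$
\rho_n\le\frac{N!}{(N-n)!\,N^n}\,\frac{\mathcal M_{N-n}(n\kappa,n\kappa)}{\mathcal M_N(0,0)}\prod_{j<l\le n}|z_l-z_j|^\beta .
$$
By (\ref{morris}) and Stirling's formula, the ratio of Morris integrals is $O(N^{\kappa n(n-1)})$. This proves the first claim.

Integrating $\rho_{n+1}(0,\cdot)$ over $[0,\delta]^n$ gives $\Pr(W(n)\le\delta)\le C\delta^{n+\beta}$ for $\delta\le1$. So $\|1/s_0\|_r$ is bounded for $r<1+\beta$, which covers the case $k<2r$. Also $\|1/W(n)\|_{2r}$ is bounded for $n=\lceil2r\rceil$. For $k\ge n$ we have
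$$
\E\,W(k)^{-r}\le(2/k)^r+\Pr(W(k)<k/2)^{1/2}\,\|1/W(n)\|_{2r}^r ,
$$
and by (ii) the probability decays faster than any power of $k$.

(iv) Let $l$ run over $-N/2<l\le N/2$, $l\ne0$, so that $\sum_lc(l)=0$. By (\ref{gold}),
$$
-\frac{x''(0)}{2p_0}=\sum_lp_l\,c(l)+\sum_lp_l\big(c(W(l))-c(l)\big).
$$
The first sum has mean zero and variance $\frac N{\kappa N+1}\sum_lc(l)^2=O(1)$. In the second we use
$$
|c(w)-c(l)|\le\frac{|w-l|}{|d(w)\,d(l)|},\qquad\frac1{|d(w)|}\le\frac\pi2\Big(\frac1{|w|}+\frac1{N-|w|}\Big).
$$
By (ii), (iii) and H\"older's inequality, the $l$-th term is $O(|l|^{-3/2})$ in $L^r$ for every $r<1+\beta$. Summing over $l$, and using H\"older's inequality once more for the factor $p_0$, gives (iv).
\end{proof}

\end{document}
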